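\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\chr}{char}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\ZZ{{\mathbb Z}}

\begin{document}

\title[A regular algebra of polynomial growth that is not coherent]{A line without points, and a regular algebra \\ of polynomial growth that is not coherent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic zero, we construct a Koszul Calabi-Yau algebra $\Pi$ whose global dimension and Gelfand-Kirillov dimension both equal five, and which is not coherent. It is presented by a quiver with two vertices, seven arrows, and seventeen quadratic relations with integer coefficients. Thus $\Pi$ is a generalized Artin-Schelter regular algebra of polynomial growth whose finitely presented graded modules are not closed under kernels.

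Three other basic tools of non-commutative projective geometry fail for $\Pi$. It has a finitely presented module whose Hilbert series involves a theta function. It has no artinian ring of fractions. For every prime $p\ge 7$, its reduction modulo $p$ is not regular of dimension five. Over a suitable tensor power of $\Pi$, no algorithm decides whether a finitely presented module has a prescribed Hilbert series at a given vertex.

The algebra $\Pi$ is obtained by adjoining a vertex to a non-commutative analogue of $\PP^4$ along a line module. The line is an isolated point of the line scheme, and no point lies on it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The precise form of our main result, Theorem~\ref{thm.main}, involves a list of relations. The following version is enough to explain what it says about regular algebras.

\begin{theorem}[Approximate version of Theorem~\ref{thm.main}]
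There is a quiver with two vertices, and a set of quadratic relations with integer coefficients, such that the resulting algebra $\Pi$ has the following properties over any field of characteristic zero.
\begin{enumerate}
\item It is Koszul and Calabi-Yau, of global dimension $5$ and Gelfand-Kirillov dimension $5$.
\item It has a finitely presented graded module with irrational Hilbert series at one vertex, and it is neither left nor right coherent.
\item It has no artinian ring of fractions.
\end{enumerate}
In characteristic $p\ge 7$, the same relations never define a regular algebra of dimension $5$.
\end{theorem}

\subsection{Regular algebras}
Artin-Schelter regular algebras \cite{AS} are the homogeneous coordinate rings of non-commutative projective spaces. They are defined by a homological condition and a growth condition. Artin, Tate and Van den Bergh showed that in dimension three these conditions have strong consequences \cite{ATV1,ATV2}: the algebras are noetherian domains, so they have abelian categories of coherent sheaves, Hilbert polynomials, and function fields. They also showed that regularity in dimension three is equivalent to a finite non-degeneracy condition on the relations.

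The homological condition makes sense for a quiver with relations, where it is equivalent to the twisted Calabi-Yau property \cite{RR1}. Reyes and Rogalski proved that such an algebra of dimension two is noetherian exactly when it has polynomial growth. They expressed the expectation that polynomial growth is what separates good behavior from bad in general \cite{RR1,RR2}.

\subsection{Coherence}
One can do geometry with less than the noetherian property. If the algebra is coherent, then its finitely presented graded modules give an abelian category of coherent sheaves \cite{Po,Mi}. Piontkovski proved coherence for connected regular algebras of dimension two, whatever their growth \cite{Pi}. G\'elinas found non-coherent regular algebras in higher dimensions \cite{Ge}. His examples have exponential growth, and they are the closest earlier results to ours.

Our theorem shows that polynomial growth does not restore coherence, even for a Koszul algebra whose growth is that of a polynomial ring of the same global dimension. Its last assertion shows that regularity of a given dimension is not a constructible condition on the coefficients of the relations over $\ZZ$.

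\subsection{Lines}
The example comes from line modules. For a non-commutative analogue of $\PP^3$, every component of the line scheme has dimension at least one, and Chirvasitu, Smith and Vancliff proved that the line scheme has degree 20 when it is a curve \cite{CSV}. In particular, such lines always move.

We construct a noetherian analogue of $\PP^4$ containing a line that does not move and has no points. The line module is $\Bbbk[x_1,x_2]$. Two generators of the algebra act on it by multiplication, and the other three act by quadratic vector fields that span the tangent space away from the origin. Its self-extensions are governed by the de Rham cohomology of the punctured plane, so in characteristic zero there are very few of them. We prove that a line with so few self-extensions can be used to adjoin a vertex to the algebra, preserving both regularity and polynomial growth.

\subsubsection{}
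Several ingredients have antecedents. Schulz found non-projective modules over Frobenius algebras whose self-extensions vanish in high degrees \cite{Sc}. The two new arrows satisfy relations of the kind found in the ADHM construction \cite{ADHM}. The ideal they generate resembles the ideal of finite matrices in an algebra of integro-differential operators \cite{Ba}. Anick encoded Diophantine equations in the Hilbert series of algebras of exponential growth \cite{An}.

\subsubsection{}
The algebra $\Pi$ is not connected, since its degree-zero component is $\Bbbk\times\Bbbk$. We do not settle the conjecture that connected regular algebras of polynomial growth are noetherian domains; see \S\ref{ssect.connected}.

\subsection{}
In \S\ref{prelim} we fix conventions, define $\Pi$, and state Theorem~\ref{thm.main}. In \S\ref{proof} we show how to adjoin a vertex along a line module, which reduces the regularity of $\Pi$ to the existence of a suitable line. In \S\ref{egs} we construct that line, finish the proof, and derive the undecidability result. In \S\ref{sect.motive} we return to the geometric meaning of the example.

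\section{Preliminaries}
\label{prelim}

Throughout, $\Bbbk$ is a field whose characteristic is zero or at least $7$.

\subsection{}
Let $B$ be a graded algebra, finitely generated in degree one over $B_0=\Bbbk\times\cdots\times\Bbbk$, and write $B^e=B\otimes B^{\rm op}$. It is {\it Calabi-Yau of dimension $d$} if it has a finite resolution by finitely generated projective bimodules, $\Ext^d_{B^e}(B,B^e)\cong B$ as bimodules, and $\Ext^i_{B^e}(B,B^e)=0$ for $i\ne d$.

We call $B$ {\it regular of dimension $d$} if it has global dimension $d$, and $\Ext^i_B(B_0,B)$ is zero for $i\neq d$ and an invertible $B_0$-bimodule for $i=d$. These are the generalized Artin-Schelter regular algebras of \cite{RR1}. Calabi-Yau algebras are regular \cite[Thm.~5.15]{RR1}.

\subsection{}
\label{ssect.koszul}
We use Koszul duality as in \cite{BGS} and \cite[Ch.~1--2]{PP}. Let $A=TV/(R)$ be a connected Koszul algebra and $\Lambda=T(V^*)/(R^\perp)$ its quadratic dual. We identify $V^*\otimes V^*$ with $(V\otimes V)^*$ without reversing the factors, and we omit tensor signs inside $TV$. Thus $\Lambda_2=R^*$ and $\Lambda_3=(VR\cap RV)^*$.

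If $M'$ is a left $\Lambda$-module and $Q$ is a left $A$-module, then $M'\otimes Q$ is a complex whose differential is multiplication by the canonical element of $V^*\otimes V$. Let $Y\subseteq V$ be a subspace, and put
$$
P=A/AY,\qquad M=\Lambda/\Lambda Y^\perp .
$$
If $P$ has a linear free resolution, then so does $M$, and their minimal resolutions have terms $A\otimes M_i^*$ and $\Lambda\otimes P_n^*$ respectively \cite[Ch.~2, \S3]{PP}. Consequently:
\begin{itemize}
\item $\Ext^i_A(P,Q)_j$ is the cohomology of $M\otimes Q$ at $M_i\otimes Q_{i+j}$;
\item for finite-dimensional $M'$, the space $\Tor_n^\Lambda(M'^*,M)$ is dual to the cohomology of $M'\otimes P$ at $M'\otimes P_n$.
\end{itemize}
The case $Y=0$, in which $P=A$ and $M=\Bbbk$, is included.

\subsection{}
\label{ssect.Pi}
Consider the quiver with vertex idempotents $e_0,e_1$, five loops $x_1,x_2,y_0,y_1,y_2$ at the vertex $0$, and two further arrows $a=e_0ae_1$ and $b=e_1be_0$. Let $\Pi$ be its path algebra modulo the relations
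\begin{equation}
\label{eq.rels0}
\begin{aligned}
{}[x_1,x_2]&=ab, & [y_1,y_2]&=4x_2y_1-4x_1y_2+9ab,\\
[y_1,y_0]&=6x_1y_0+4x_2y_2,\qquad & [y_2,y_0]&=6x_2y_0-4x_1y_1,\\
[y_0,x_1]&=x_2^2, & [y_0,x_2]&=-x_1^2,\\
[y_1,x_1]&=x_1^2, & [y_1,x_2]&=-x_1x_2-3x_2x_1,\\
[y_2,x_1]&=-x_2x_1-3x_1x_2, & [y_2,x_2]&=x_2^2,
\end{aligned}
\end{equation}
and
\begin{equation}
\label{eq.rels1}
y_0a=y_1a=y_2a=0,\qquad by_0=b(y_1-2x_1)=b(y_2-2x_2)=0,\qquad ba=0 .
\end{equation}
Every arrow has degree one.

\begin{theorem}
\label{thm.main}
In {\rm (1)--(3)}, assume $\chr(\Bbbk)=0$.
\begin{enumerate}
\item The algebra $\Pi$ is Koszul and Calabi-Yau of dimension $5$. The Hilbert series of the spaces $e_i\Pi e_j$ form the matrix
\begin{equation}
\label{eq.hilb}
\begin{pmatrix}(1-t)^{-5}&0\\0&0\end{pmatrix}
+\frac{1}{1-t^5}\begin{pmatrix}h^2&h\\h&1\end{pmatrix},
\qquad h=\frac{t}{(1-t)^2}.
\end{equation}
In particular, $\Pi$ has Gelfand-Kirillov dimension $5$.
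\item There is a finitely presented graded right $\Pi$-module $F$ with
\begin{equation}
\label{eq.theta}
\sum_n\dim(F_ne_1)\,t^n\;=\;\frac{t(1-t^4)}{(1-t)^2}+\sum_{m\ge1}t^{m^2+4}.
\end{equation}
The algebra $\Pi$ is neither left nor right coherent, even in the graded sense.
\item The ideal $\Pi e_1\Pi$ is a direct sum of infinitely many non-zero right ideals, so $\Pi$ is not an order in an artinian ring. The quotient $\Pi/\Pi e_1\Pi$ is a noetherian domain of Gelfand-Kirillov dimension $5$.
\item If $\chr(\Bbbk)=p\ge7$, then $\Pi$ is not Koszul and is not regular of dimension $5$.
\end{enumerate}
\end{theorem}

\section{The proof of Theorem~\ref{thm.main}}
\label{proof}

This section contains the general part of the proof. We enlarge the quadratic dual of a regular algebra to a symmetric algebra with two vertices, and then give a condition under which the result is Koszul. The hypotheses are verified in \S\S\ref{ssect.A}--\ref{ssect.rho}.

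\subsection{}
Keep the notation of \S\ref{ssect.koszul}. Assume that $\Lambda$ has Hilbert series $(1+t)^5$ and is symmetric. This means that there is a linear form $\tr$, supported on $\Lambda_5$, for which $\tr(\lambda\mu)$ is a non-degenerate symmetric bilinear form. We impose the following conditions on $P$.
\begin{enumerate}
\item[(L1)] $P$ has a linear free resolution with ranks $1,3,3,1$, and $\Ext_A^i(P,A)=0$ for $i\ne3$.
\item[(L2)] $\Ext^i_A(P,P)_{-i}$ has dimension $1,0,1,1$ for $i=0,1,2,3$.
\end{enumerate}
By (L1), $P$ has Hilbert series $(1-t)^{-2}$, so it is a line module, and $M$ has Hilbert series $(1+t)^3$.

Let $N=\Hom_\Lambda(M,\Lambda)$, and write $N_i$ for the maps of degree $i$. Since $\Lambda$ is symmetric, $n\mapsto\tr\circ\, n$ is an isomorphism of right modules $N\to M^*$. It identifies $N_i$ with $M_{5-i}^*$. In particular, $N_2$ is spanned by a single map $\iota$. The element
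$$
\rho:=\iota(1)\in\Lambda_2=R^*
$$
spans the space of elements in $\Lambda_2$ annihilated on the left by $Y^\perp$.

\begin{lemma}
\label{lem.N}
The module $N$ is generated by $\iota$ and has a linear free resolution. The map $\iota$ is injective.
\end{lemma}
\begin{proof}
By \S\ref{ssect.koszul}, $\Tor_n^\Lambda(N,\Bbbk)$ is dual to the cohomology of $M\otimes A$ at $M\otimes A_n$. The same complex computes $\Ext_A(P,A)$, so by (L1) this cohomology comes only from $M_3\otimes A_n$. That proves the first statement. If $\iota(m)=0$, then every element of $N=\iota\Lambda$ vanishes at $m$, so $m=0$.
\end{proof}

Let $Y'\subseteq V$ be the subspace orthogonal to $\{f\in V^*\mid \rho f=0\}$. Its dimension is $\dim N_3=3$, and
\begin{equation}
\label{eq.Yprime}
Y'=(\rho\otimes 1)(VR\cap RV).
\end{equation}
Our third condition is
\begin{enumerate}
\item[(L3)] $\rho$ does not vanish on $R\cap VY$.
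\end{enumerate}
It says that $\rho\cdot 1\ne0$ in $M$. By Lemma~\ref{lem.N}, it implies that $\rho^2=\iota(\rho\cdot1)\ne0$.

\subsection{}
Define
$$
\Gamma:=\begin{pmatrix}\Lambda&M\\N&\Bbbk\oplus(N\otimes_\Lambda M)\end{pmatrix}.
$$
This is the ring of the Morita context with products $m\cdot n=n(m)$ and $n\cdot m=n\otimes m$. The remaining products are
$$
m\cdot(n\otimes m')=n(m)m',\qquad (n\otimes m)\cdot n'=n\,n'(m),\qquad (n\otimes m)(n'\otimes m')=n\otimes n'(m)m'.
$$
We grade $\Gamma$ by placing $\Lambda_i$ in degree $i$, $M_i$ in degree $i+1$, and $N_i$ in degree $i-1$. Then $\Gamma_0=K:=\Bbbk e_0\oplus\Bbbk e_1$.

For this grading, the dual of $M_i\otimes P_n$ contributes to $\Tor^\Lambda_n(N,M)$ in degree $(4-i)+n+1$. Therefore \S\ref{ssect.koszul} gives
\begin{equation}
\label{eq.tor}
\Tor^\Lambda_{i+j}(N,M)_{j+5}\;\cong\;\big(\Ext_A^i(P,P)_j\big)^* .
\end{equation}

\begin{proposition}
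\label{prop.symm}
If {\rm (L1)--(L3)} hold, then $\Gamma$ is symmetric with respect to a linear form supported on $\Gamma_5$.
\end{proposition}
\begin{proof}
Define $\tau$ to be $\tr$ on $\Lambda$, to be zero on $M$, $N$ and $e_1$, and to satisfy $\tau(n\otimes m)=\tr(n(m))$. This is well defined because $\tr$ is symmetric. We have $\tau(m\cdot n)=\tau(n\cdot m)$ and
\begin{equation}
\label{eq.tau}
\tau\big((n\otimes m)(n'\otimes m')\big)=\tr\big(n'(m)\,n(m')\big),
\end{equation}
so the associated bilinear form is symmetric. It is non-degenerate on $\Lambda$, and it pairs $M$ perfectly with $N$.

It remains to consider $e_1\Gamma e_1$. By \eqref{eq.tor} and (L2), this space has dimension one in each of the degrees $0,2,3,5$ and is zero in the others. Degrees $0$ and $5$ are paired because $\tau$ is non-zero on $N\otimes_\Lambda M$. Since $\rho^2\neq0$, there is $f\in\Lambda_1$ with $\tr(\rho f\rho)\ne0$. By \eqref{eq.tau}, the elements $\iota\otimes1$ and $\iota\otimes (f\cdot 1)$, of degrees $2$ and $3$, pair non-trivially.
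\end{proof}

\subsection{}
We compute $\Tor_n^\Gamma(K,K)$, for $n\ge1$, from the reduced bar complex. It is spanned by words $[\gamma_1|\cdots|\gamma_n]$ in composable homogeneous elements of positive degree. Its differential is the alternating sum of the products of adjacent letters. A word has a {\it length} $n$ and a {\it degree} $\sum\deg\gamma_i$. We call a homology class {\it diagonal} if these are equal. Thus $\Gamma$ is Koszul if and only if all classes are diagonal.

Each bar in a word sits at one of the two vertices. Let $B_{uv}$ be the subcomplex spanned by the words that begin at the vertex $u$, end at the vertex $v$, and have all their bars at the vertex $0$.

\begin{proposition}
\label{prop.ss}
Assume {\rm (L1)}. There is a spectral sequence converging to $e_u\Tor^\Gamma_{\ge1}(K,K)e_v$, with differentials that preserve degree and lower length by one, whose first page is
\begin{equation}
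\label{eq.E1}
H(B_{uv})\;\oplus\;\bigoplus_{q\ge0}H(B_{u1})\otimes H(B_{11})^{\otimes q}\otimes H(B_{1v}).
\end{equation}
The spaces $H(B_{00})$, $H(B_{01})$ and $H(B_{10})$ are diagonal, with Hilbert series $(1-t)^{-5}$, $h$ and $h$. The space $H(B_{11})$ is the sum, over $i+j\ge1$, of the spaces $(\Ext^i_A(P,P)_j)^*$, placed in length $i+j+2$ and degree $j+5$.
\end{proposition}
\begin{proof}
Filter the bar complex by the number of bars at the vertex $1$. This filtration is finite in each degree. In the associated graded complex, one multiplies only across bars at the vertex $0$. Cutting a word at its other bars, and applying the K\"unneth formula, gives \eqref{eq.E1}.

Up to a shift in length, $B_{00}$, $B_{01}$ and $B_{10}$ are the bar complexes computing $\Tor^\Lambda(\Bbbk,\Bbbk)$, $\Tor^\Lambda(\Bbbk,M)$ and $\Tor^\Lambda(N,\Bbbk)$. (In the Hilbert series of $H(B_{00})$ we include the constant term $1$.) The modules $\Bbbk$, $M$ and $N$ have linear resolutions, and $M$ and $N$ are generated in degree one inside $\Gamma$. Hence these three spaces are diagonal. Their Hilbert series follow from those of $\Lambda$, $M$ and $N$.

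The words of length at least two in $B_{11}$ form the bar complex computing $\Tor^\Lambda(N,M)$, with $\Tor_n$ in length $n+2$. The words of length one form $N\otimes_\Lambda M$, and the differential from length two to length one is the quotient map. Therefore $H(B_{11})=\Tor^\Lambda_{\ge1}(N,M)$. Now apply \eqref{eq.tor}.
\end{proof}

\begin{corollary}
\label{cor.dual}
Assume {\rm (L1)}. Then $\Gamma$ is quadratic. Its quadratic dual $\Pi(A,P)$ is generated by the loops $V$ at the vertex $0$ and arrows $a=e_0ae_1$ and $b=e_1be_0$, subject to
\begin{equation}
\label{eq.general}
s=\rho(s)\,ab\quad(s\in R),\qquad Ya=0,\qquad bY'=0,\qquad ba=0.
\end{equation}
\end{corollary}
\begin{proof}
Classes in $H(B_{11})$ have length at least three. Hence $\Tor_1^\Gamma(K,K)$ and $\Tor^\Gamma_2(K,K)$ are diagonal, so $\Gamma$ is quadratic. We have
$$
\Gamma_1=V^*\oplus M_0\oplus\Bbbk\iota,\qquad \Gamma_2=\Lambda_2\oplus M_1\oplus N_3\oplus\Bbbk(\iota\otimes1).
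$$
Let $a$ and $-b$ be dual to $1\in M_0$ and $\iota$. The relations of the quadratic dual are the image of the transpose of the multiplication $\Gamma_1\otimes_K\Gamma_1\to\Gamma_2$. The four summands of $\Gamma_2$ give the four kinds of relation in \eqref{eq.general}.
\end{proof}

Our last condition is
\begin{enumerate}
\item[(L4)] $\Ext^3_A(P,P)_0=\Bbbk$, and $\Ext_A^i(P,P)_j=0$ for all other $(i,j)$ with $i+j\ge1$.
\end{enumerate}

\begin{theorem}
\label{thm.vertex}
If {\rm (L1)--(L4)} hold, then $\Pi(A,P)$ is Koszul and Calabi-Yau of dimension $5$, and its matrix of Hilbert series is \eqref{eq.hilb}.
\end{theorem}
\begin{proof}
By (L4), $H(B_{11})$ is spanned by one class, of length $5$ and degree $5$. The whole of \eqref{eq.E1} is therefore diagonal, so the spectral sequence degenerates and $\Gamma$ is Koszul. It follows that $B:=\Pi(A,P)$ is Koszul and that $\dim e_uB_ne_v=\dim e_u\Tor_n^\Gamma(K,K)e_v$. Summing \eqref{eq.E1}, together with $B_0=K$, gives \eqref{eq.hilb}.

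The Calabi-Yau property follows by a standard argument (cf.\ \cite{BSW}). The Koszul bimodule resolution of $B$ has terms $B\otimes_K\Gamma_i^*\otimes_KB$ for $0\le i\le5$. Its $i$-th differential is $d'+(-1)^id''$, where $d'$ moves the first letter of a tensor into the left copy of $B$ and $d''$ moves the last letter into the right copy. Applying $\Hom_{B^e}(-,B^e)$ replaces $\Gamma_i^*$ by $\Gamma_i$.

The form $\tau$ of Proposition~\ref{prop.symm} identifies $\Gamma_i$ with $\Gamma_{5-i}^*$. Because $\tau$ is symmetric, this identification takes the transpose of $d'$ to $d''$ and the transpose of $d''$ to $d'$. The transpose of the $i$-th differential thus becomes
$$
d''+(-1)^id'=\pm\big(d'+(-1)^{6-i}d''\big),
$$
which is the $(6-i)$-th differential up to sign. The resolution is therefore self-dual.
\end{proof}

\section{Examples}
\label{egs}

We first construct a pair $(A,P)$ for which $\Pi(A,P)$ is the algebra in \S\ref{ssect.Pi}. We then study its modules.

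\subsection{A non-commutative analogue of $\PP^4$}
\label{ssect.A}
Let $O=\Bbbk[x_1,x_2]$ and $U=\operatorname{Spec}(O)-\{0\}$. The vector fields
$$
\delta_0=x_2^2\partial_1-x_1^2\partial_2,\qquad
\delta_1=x_1^2\partial_1-4x_1x_2\partial_2,\qquad
\delta_2=x_2^2\partial_2-4x_1x_2\partial_1
$$
satisfy
\begin{equation}
\label{eq.brackets}
[\delta_1,\delta_2]=4x_2\delta_1-4x_1\delta_2,\quad
[\delta_1,\delta_0]=6x_1\delta_0+4x_2\delta_2,\quad
[\delta_2,\delta_0]=6x_2\delta_0-4x_1\delta_1 .
\end{equation}
The signed $2\times2$ minors of their coefficient matrix are
$$
f_0=-15x_1^2x_2^2,\qquad f_1=4x_1^3x_2-x_2^4,\qquad f_2=x_1^4-4x_1x_2^3 .
$$
These have no common zero in $U$, so the $\delta_i$ span the tangent bundle of $U$.

Let $Y$ have basis $y_0,y_1,y_2$, let $L=O\otimes Y$, and map $L$ to $\operatorname{Der}(O)$ by $y_i\mapsto\delta_i$. The kernel is freely generated by
$$
G:=f_0y_0+f_1y_1+f_2y_2 .
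$$
Define a bracket on $L$ by the formulas \eqref{eq.brackets} and the Leibniz rule. The Jacobi expression on $y_0,y_1,y_2$ lies in $OG$ and has quadratic coefficients, so it is zero. Hence $L$ is a Lie-Rinehart algebra over $O$.

Let $A$ be its enveloping algebra, graded so that $V=\Bbbk x_1\oplus\Bbbk x_2\oplus Y$ has degree one. Its defining relations are \eqref{eq.rels0} with $ab$ replaced by $0$. The module $P=A/AY$ is $O$, with $y_i$ acting as $\delta_i$.

\begin{lemma}
\label{lem.A}
The algebra $A$ is a Koszul noetherian domain with Hilbert series $(1-t)^{-5}$. Its quadratic dual is symmetric, and $P$ satisfies {\rm (L1)}.
\end{lemma}
\begin{proof}
Filter $A$ by degree in the $y_i$. By Rinehart's theorem \cite[Thm.~3.1]{Ri}, the associated graded ring is the polynomial ring $O[y_0,y_1,y_2]$. This gives the first statement. The module $P$ has a resolution $A\otimes\bigwedge^\bullet Y$ whose associated graded complex is the Koszul complex on $y_0,y_1,y_2$ \cite[\S4]{Ri}. This resolution is linear. Its dual is exact except at the last place, because the same holds for the associated graded complex. This proves (L1).

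By \cite[Thm.~2]{LL}, $A$ is twisted Calabi-Yau of dimension $5$, with a Nakayama automorphism that fixes $O$ and sends $y_i$ to $y_i+c_i+\dv(\delta_i)$. Here $c_i$ is the sum over $j$ of the coefficient of $y_j$ in $[y_i,y_j]$. For $i=0,1,2$, the $c_i$ are $0,2x_1,2x_2$ and the divergences are $0,-2x_1,-2x_2$. So this automorphism is the identity.

For a connected noetherian Koszul regular algebra of dimension $d$, the quadratic dual is Frobenius \cite[Prop.~5.10]{Sm}, and the two Nakayama automorphisms correspond under duality up to the sign $(-1)^{d+1}$ on generators \cite[Thm.~9.2]{VdB1}. Since $d=5$, the algebra $\Lambda$ is symmetric.
\end{proof}

\subsection{The self-extensions of the line}

\begin{proposition}
\label{prop.ext}
\leavevmode
\begin{enumerate}
\item For $j\le0$, the space $\Ext^i_A(P,P)_j$ has dimension one if $(i,j)$ is $(0,0)$, $(3,0)$, $(2,-2)$ or $(3,-3)$, and is zero otherwise.
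\item If $j>0$ and $j(j+5)\ne0$ in $\Bbbk$, then $\Ext_A^i(P,P)_j=0$ for all $i$.
\item If $\chr(\Bbbk)=p>0$, then $\Ext^1_A(P,P)_{p-5}\ne0$.
\end{enumerate}
In particular, {\rm (L2)} holds, and {\rm (L4)} holds when $\chr(\Bbbk)=0$.
\end{proposition}
\begin{proof}
For a graded $A$-module $Q$, the space $\Ext_A^i(P,Q)_j$ is the cohomology of the Chevalley-Eilenberg complex with terms $\Hom(\bigwedge^iY,Q_{i+j})$. Let $\mathcal C^\bullet=\bigwedge^\bullet L^*|_U$ be the corresponding complex of sheaves on $U$ for $Q=P$. We first compute its hypercohomology.

For $\alpha\in L$ we have $[\alpha,G]=\omega(\alpha)G$, where $\omega$ is $O$-linear and $\omega(G)=0$. Thus $\omega$ is a $1$-form on $U$ of degree zero, where $\deg(dx_i)=1$. Every $1$-form on $U$ extends to the plane, so $\omega=0$. The Lie derivative along $G$ therefore vanishes, and contraction with $G$ anticommutes with the differential. This gives an exact sequence of complexes
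\begin{equation}
\label{eq.ses}
0\longrightarrow\Omega_U^\bullet\longrightarrow\mathcal C^\bullet\longrightarrow\Omega_U^{\bullet}[-1]\longrightarrow0,
\end{equation}
in which the second map raises degree by $5$.

Compute hypercohomology with the cover $x_1\ne0$, $x_2\ne0$. Cartan's formula for the Euler vector field shows that $\HH^*(U,\Omega^\bullet)_m$ is annihilated by $m$. We have $H^0(U,\mathcal O)=O$, while $W:=H^1(U,\mathcal O)$ is zero in degrees greater than $-2$ and has $W_{-2}=\Bbbk$. In degree zero, therefore, only $H^0(U,\mathcal O)$ and $H^1(U,\Omega^2)$ contribute. So $\HH^i(U,\Omega^\bullet)_0$ is $\Bbbk$ for $i=0,3$ and is zero otherwise. From \eqref{eq.ses} we deduce that
\begin{itemize}
\item $\HH^*(U,\mathcal C)_j=0$ if $j(j+5)\ne0$ in $\Bbbk$;
\item $\HH^i(U,\mathcal C)_0$ is $\Bbbk$ for $i=0,3$ and is zero otherwise;
\item in characteristic $p$, the space $\HH^1(U,\mathcal C)_{p-5}\cong\HH^0(U,\Omega^\bullet)_p$ contains $x_1^p$.
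\end{itemize}

The two rows of the hypercohomology spectral sequence give an exact sequence
$$
\cdots\to\Ext^{i-2}_A(P,W)\to\Ext_A^i(P,P)\to\HH^i(U,\mathcal C)\to\Ext_A^{i-1}(P,W)\to\cdots.
$$
If $j\ge-1$, the complex computing $\Ext_A(P,W)_j$ is zero, so $\Ext_A^i(P,P)_j\cong\HH^i(U,\mathcal C)_j$. If $j=-2$, that complex is a single copy of $\Bbbk$ at $i=0$, and $\HH^*(U,\mathcal C)_{-2}=0$. Hence $\Ext_A(P,P)_{-2}$ is $\Bbbk$, at $i=2$. Finally, the complex computing $\Ext_A(P,P)_j$ is a single copy of $\Bbbk$ at $i=3$ when $j=-3$, and it is zero when $j<-3$.
\end{proof}

\subsection{The relations}
\label{ssect.rho}
Let $D_i$ be the derivation of the free algebra $\Bbbk\langle x_1,x_2\rangle$ for which $D_i(x_j)$ is the right-hand side of the formula for $[y_i,x_j]$ in \eqref{eq.rels0}. The space $R$ has a basis consisting of $r=[x_1,x_2]$, the six elements $r_{ij}=[y_i,x_j]-D_i(x_j)$, and
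\begin{align*}
s_0&=[y_1,y_2]-4x_2y_1+4x_1y_2,\\
s_1&=[y_1,y_0]-6x_1y_0-4x_2y_2,\\
s_2&=[y_2,y_0]-6x_2y_0+4x_1y_1 .
\end{align*}

\begin{lemma}
\label{lem.rho}
After rescaling $\iota$, we have $\rho(r)=1$, $\rho(s_0)=9$, and $\rho(r_{ij})=\rho(s_1)=\rho(s_2)=0$. The space $Y'$ is spanned by $y_0$, $y_1-2x_1$ and $y_2-2x_2$. Hence {\rm (L3)} holds and $\Pi(A,P)=\Pi$.
\end{lemma}
\begin{proof}
The equation $Y^\perp\rho=0$ says that $(1\otimes\rho)(VR\cap RV)\subseteq Y$. Hence there is a linear map $\Theta:VR+RV\to V/Y$ with $\Theta(vs)=\rho(s)v$ and $\Theta(sv)=0$ for $v\in V$ and $s\in R$.

In $TV$ we have
\begin{equation}
\label{eq.jacobi}
[y_i,r]-D_i(r)=[r_{i1},x_2]+[x_1,r_{i2}],
\end{equation}
where $D_0(r)=0$, $D_1(r)=-2rx_1$ and $D_2(r)=-2rx_2$. Applying $\Theta$ gives $\rho(r_{i2})x_1-\rho(r_{i1})x_2=0$, so every $\rho(r_{ij})$ is zero.

Write $\equiv$ for equality modulo $\sum(Vr_{ij}+r_{ij}V)$, a space on which $\Theta$ vanishes. Since $[[y_i,y_j],x_1]\equiv[D_i,D_j](x_1)$, we find
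\begin{align*}
[[y_1,y_2],x_1]&\equiv3x_1^2x_2+14x_1x_2x_1+3x_2x_1^2,&
[s_0,x_1]&\equiv-9x_1r+rx_1+4ry_1,\\
[[y_1,y_0],x_1]&\equiv-2x_1x_2^2-4x_2x_1x_2-4x_2^2x_1,&
[s_1,x_1]&\equiv-8rx_2+4ry_2 .
\end{align*}
Applying $\Theta$ gives $\rho(s_0)=9\rho(r)$ and $\rho(s_1)=0$. The substitution $x_1\leftrightarrow x_2$, $y_1\leftrightarrow y_2$, $y_0\mapsto-y_0$ sends $s_1$ to $-s_2$ and permutes the $r_{ij}$ up to sign, so the same calculation gives $\rho(s_2)=0$. Since $\rho\ne0$, we may take $\rho(r)=1$.

Rearranging \eqref{eq.jacobi} shows that $ry_i+D_i(r)+r_{i1}x_2-r_{i2}x_1$ lies in $VR\cap RV$. By \eqref{eq.Yprime}, $Y'$ contains the three stated elements, so they span it. Finally, $s_0\in R\cap VY$ and $\rho(s_0)\ne0$.
\end{proof}

Theorem~\ref{thm.main}(1) now follows from Theorem~\ref{thm.vertex}.

\subsection{Reduction modulo $p$}
We prove Theorem~\ref{thm.main}(4). Suppose $\chr(\Bbbk)=p\ge7$. By Propositions~\ref{prop.ss} and~\ref{prop.ext}, the only degree less than $p$ in which $H(B_{11})$ is non-zero is $5$. In degree $p$, it contains a non-zero class of length $p-2$. Since $5$ does not divide $p$, the degree-$p$ part of \eqref{eq.E1} for $u=v=1$ lies entirely in its first summand. That class therefore survives, and it is not diagonal. Hence $\Gamma$ is not Koszul, and neither is its quadratic dual $\Pi$.

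Suppose that $\Pi$ were regular of dimension $5$, and let $Q_\bullet$ be the minimal projective resolution of $\Pi_0$. Its dual $\Hom_\Pi(Q_\bullet,\Pi)$ is a minimal resolution of an invertible $\Pi_0$-bimodule, so $Q_5$ is a sum of two indecomposable projectives. The degree-$5$ part of $\Tor_5^\Pi(\Pi_0,\Pi_0)$ is $\Gamma_5^*$, which has dimension two. So $Q_5$ is generated in degree $5$. Minimality of the dual resolution now forces $Q_i$ to be generated in degrees at most $i$. Thus $\Pi$ would be Koszul, a contradiction.

\subsection{The ideal of the new vertex}
\label{ssect.ideal}
For the rest of the paper, $\chr(\Bbbk)=0$. Put $E=e_0\Pi e_1$ and $S=e_1\Pi e_1$, and let $S_+=bE$ be the part of $S$ in positive degrees. The relations show that $\Pi/\Pi e_1\Pi=A$.

\begin{lemma}
\label{lem.E}
Let $g=bx_1^3a$.
\begin{enumerate}
\item $S$ is the polynomial ring $\Bbbk[g]$.
\item If $q$ is a word in $x_1,x_2$, then $bqa=g$ when $q$ is $x_1^3$ or $x_2^3$, and $bqa\in g^2S$ otherwise.
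\item $E$ is a free right $S$-module on the elements $x_1^ix_2^ja$. The map $\phi\mapsto\phi a$ is an isomorphism of left $A$-modules $O\to E/Eg$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ideal $e_0\Pi e_1\Pi e_0$ annihilates $E/ES_+$. So $E/ES_+$ is an $A$-module generated by $a$, and it is a quotient of $A/AY=O$. It follows that $\phi\mapsto b\phi a$ is a well-defined surjection $O\to S_+/S_+^2$. By \eqref{eq.rels1}, this map vanishes on $1$ and on the images of $\delta_0$, $\delta_1-2x_1$ and $\delta_2-2x_2$. Now
\begin{align*}
(\delta_1-2x_1)(x_1^ix_2^j)&=(i-4j-2)\,x_1^{i+1}x_2^j,\\
(\delta_2-2x_2)(x_1^ix_2^j)&=(j-4i-2)\,x_1^ix_2^{j+1}.
\end{align*}
These images contain every monomial other than $1$, $x_1^3$ and $x_2^3$. Moreover, $\delta_0(x_1x_2)=x_2^3-x_1^3$. Hence $g$ generates $S$, and (2) holds.

By \eqref{eq.hilb}, $S$ has Hilbert series $(1-t^5)^{-1}$, which gives (1). The elements in (3) generate $E$ over $S$. They do so freely, because $E$ has Hilbert series $h/(1-t^5)$.
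\end{proof}

By the lemma,
$$
\Pi e_1\Pi=e_1\Pi+\sum_{i,j\ge0}x_1^ix_2^ja\,\Pi .
$$
By \eqref{eq.hilb}, the Hilbert series of $e_1\Pi$ and $\Pi e_1\Pi$ are $(1+h)/(1-t^5)$ and $(1+h)^2/(1-t^5)$. The sum is therefore direct, and each summand is a shift of $e_1\Pi$. A right order in an artinian ring contains no infinite direct sum of non-zero right ideals.

Direct substitution in \eqref{eq.rels0} and \eqref{eq.rels1} shows that $\Pi$ has a graded anti-automorphism fixing $e_0,e_1,x_1,x_2$, with
\begin{equation}
\label{eq.anti}
y_0\mapsto-y_0,\qquad y_1\mapsto2x_1-y_1,\qquad y_2\mapsto 2x_2-y_2,\qquad a\mapsto b,\qquad b\mapsto-a .
\end{equation}
So $\Pi$ is not a left order in an artinian ring either. Together with Lemma~\ref{lem.A}, this proves Theorem~\ref{thm.main}(3).

\subsection{A module with irrational Hilbert series}
Regard $G=\sum f_iy_i$ as an element of $e_0\Pi e_0$, reading the monomials in the $f_i$ as words in the order in which they are written in \S\ref{ssect.A}. Define the finitely generated right ideal
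$$
J:=G\,\Pi+\sum_{i+j\le3}x_1^ix_2^j\,ab\,\Pi .
$$

\begin{lemma}
\label{lem.J}
We have $Je_1=Eg$.
\end{lemma}
\begin{proof}
Since $G$ acts as zero on $O$, we have $GE\subseteq Eg$. Also $abE=agS$. Hence $Je_1$ is an $S$-submodule of $Eg$. By Nakayama's lemma, it suffices to show that it maps onto $Eg/Eg^2$, which we identify with $O$ by $\phi\mapsto\phi ag$. The generators $x_1^ix_2^jab$ account for $O_{\le3}$.

Because $e_1\Pi e_0\cdot E_{\ge5}\subseteq S_{\ge6}=g^2S$, the space $(E/Eg^2)_{\ge5}$ is an $A$-module. It has the submodule $Eg/Eg^2\cong O$, with quotient $O_{\ge4}$. The element $G$ annihilates both, and it commutes with $x_1$ and $x_2$ in $A$. It therefore induces an $O$-linear map $O_{\ge4}\to O$ of degree zero. Any such map is multiplication by a scalar $c$, and we must show that $c\ne0$.

For $\phi\in\Bbbk\langle x_1,x_2\rangle$, the relations give $y_i\phi a=D_i(\phi)a$. Thus $Gx_1^4a=\psi a$, where $\psi=\sum f_iD_i(x_1^4)$. The image of $\psi$ in $O$ is zero, so $\psi=\sum\gamma_{w,q}\,wrq$ for some words $w,q$ and scalars $\gamma_{w,q}$. In $\Pi$ we have $wrqa=wa\cdot bqa$. By Lemma~\ref{lem.E}(2),
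$$
c=\gamma_{x_1^4,\,x_1^3}+\gamma_{x_1^4,\,x_2^3}.
$$
The only product $wrq$ involving the word $x_1^5x_2^4$ is $x_1^4rx_2^3$. That word does not occur in $\psi$, so the second term is zero.

For the first term, put $w_j=x_1^{8-j}x_2x_1^j$, so that $x_1^{7-j}rx_1^j=w_j-w_{j+1}$. The part of $\psi$ that is linear in $x_2$ is
$$
x_1^4D_2(x_1^4)+4x_1^3x_2D_1(x_1^4)=-3w_0-4w_1-4w_2-4w_3-w_4+16w_5 .
$$
When this is written in terms of the differences $w_j-w_{j+1}$, the coefficient of $w_3-w_4$ is $-3-4-4-4$. Hence $c=-15$.
\end{proof}

Put $u=x_1x_2$ and $\theta_i=x_i\partial_i$. The elements $x_2y_1$ and $x_1y_2$ act on $O$ as $u(\theta_1-4\theta_2)$ and $u(\theta_2-4\theta_1)$. Hence each of the operators $u$, $u\theta_1$ and $u\theta_2$ is given by an element of $A_2$. Choose $z\in e_0\Pi_4e_0$ acting on $O$ as $(u\theta_1)^2-u\cdot u\theta_2$. Then
$$
z\cdot x_1^ix_2^j=(i^2+i-j)\,x_1^{i+2}x_2^{j+2}.
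$$
The kernel of $z$ is spanned by the monomials with $j=i^2+i$. These have degrees $(i+1)^2-1$ for $i\ge0$.

Let $F=e_0\Pi/(J+z\Pi)$. It is finitely presented. By Lemmas~\ref{lem.E} and~\ref{lem.J}, $Fe_1$ is $O/zO$ with degrees raised by one. This gives \eqref{eq.theta}.

The series \eqref{eq.theta} is not rational, because $\sum t^{m^2}$ has infinitely many terms and arbitrarily long gaps. Suppose $\Pi$ were graded right coherent. Since $\Pi$ has finite global dimension, $F$ would have a finite resolution by finitely generated graded projective modules. Then \eqref{eq.theta} would be rational, by \eqref{eq.hilb}. So $\Pi$ is not graded right coherent, and hence not right coherent. The anti-automorphism \eqref{eq.anti} gives the same conclusion on the left. This completes the proof of Theorem~\ref{thm.main}.

\subsection{Higher dimensions}
The tensor power $\Pi^{\otimes n}$ is Koszul and Calabi-Yau, with global dimension and Gelfand-Kirillov dimension $5n$. Write $e=e_1^{\otimes n}$.

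\begin{corollary}
\label{cor.H10}
Let $\Bbbk=\mathbb Q$. There is an $n$ for which no algorithm decides, given a finite presentation of a graded right $\Pi^{\otimes n}$-module $F$ and a rational function, whether that function is the Hilbert series of $Fe$.
\end{corollary}
\begin{proof}
Let $f$ be an integer polynomial of degree $d\ge1$ in $2n$ variables. The products of $d$ operators chosen from $u$, $u\theta_1$, $u\theta_2$ span the operators $u^d\phi(\theta_1,\theta_2)$ with $\deg\phi\le d$. We can therefore write down an element $z_f\in(e_0\Pi e_0)^{\otimes n}$, of degree $2nd$, that sends the monomial $x^\alpha\in O^{\otimes n}$ to $f(\alpha)(u^{\otimes n})^dx^\alpha$.

Let $F$ be the quotient of $(e_0\Pi/J)^{\otimes n}$ by the submodule generated by $z_f$. By Lemma~\ref{lem.J}, $Fe$ is $O^{\otimes n}/z_fO^{\otimes n}$ with degrees raised by $n$. Its Hilbert series is $t^n(1-t^{2nd})(1-t)^{-2n}$ if and only if $f$ has no zero in $\mathbb N^{2n}$. For a sufficiently large fixed $n$, this condition is undecidable \cite{Ma}.
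\end{proof}

\section{Motivation}
\label{sect.motive}

\subsection{Points and lines}
The algebra $A$ in \S\ref{ssect.A} has all the properties usually asked of a homogeneous coordinate ring for a non-commutative $\PP^4$. A point lies on a line when the point module is a quotient of the line module.

A non-zero graded submodule of $P$ is an ideal of $O$ that is stable under the $\delta_i$. These vector fields span the tangent spaces of $U$, so in characteristic zero such an ideal has no zeros in $U$. Every proper graded quotient of $P$ is therefore finite-dimensional, and no point of any multiplicity lies on $P$. The equality $\Ext_A^1(P,P)_0=0$ says that $P$ is a reduced isolated point of the line scheme.

By Proposition~\ref{prop.ss}, a first-order deformation of $P$ would contribute a non-diagonal class to $H(B_{11})$. This is why we work with an analogue of $\PP^4$: in an analogue of $\PP^3$, every line deforms \cite{CSV}.

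\subsection{Connected algebras}
\label{ssect.connected}
The algebra $\Pi$ can be rewritten as a $\ZZ$-algebra, whose component indexed by $(2m+i,\,2n+j)$ is $e_i\Pi_{n-m}e_j$ for $i,j\in\{0,1\}$. This $\ZZ$-algebra is connected, and it is Artin-Schelter regular in the sense of \cite{VdB2}, which includes polynomial growth. Its modules are the graded $\Pi$-modules, so it is not coherent.

Our construction does not give a connected graded algebra of this kind. The projective module $e_1\Pi$ has Gelfand-Kirillov dimension $3$, while $\Pi$ has Gelfand-Kirillov dimension $5$. Over a connected graded algebra, every finitely generated graded projective module is free, so no such module exists. Theorem~\ref{thm.main} thus shows that a proof of coherence for connected regular algebras of polynomial growth must use the fact that there is only one vertex. The Calabi-Yau property, the Koszul property, and the equality of the two dimensions are not enough.

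\begin{thebibliography}{99}

\bibitem{An} D.~J. Anick, Diophantine equations, Hilbert series, and undecidable spaces, {\it Ann. of Math.} {\bf 122} (1985), 87--112.

\bibitem{AS} M. Artin and W.~F. Schelter, Graded algebras of global dimension 3, {\it Adv. Math.} {\bf 66} (1987), 171--216.

\bibitem{ATV1} M. Artin, J. Tate and M. Van den Bergh, Some algebras associated to automorphisms of elliptic curves, in {\it The Grothendieck Festschrift, Vol.~I}, Birkh\"auser, 1990, 33--85.

\bibitem{ATV2} M. Artin, J. Tate and M. Van den Bergh, Modules over regular algebras of dimension 3, {\it Invent. Math.} {\bf 106} (1991), 335--388.

\bibitem{ADHM} M.~F. Atiyah, N.~J. Hitchin, V.~G. Drinfeld and Yu.~I. Manin, Construction of instantons, {\it Phys. Lett. A} {\bf 65} (1978), 185--187.

\bibitem{Ba} V.~V. Bavula, The algebra of integro-differential operators on a polynomial algebra, {\it J. London Math. Soc.} {\bf 83} (2011), 517--543.

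\bibitem{BGS} A. Beilinson, V. Ginzburg and W. Soergel, Koszul duality patterns in representation theory, {\it J. Amer. Math. Soc.} {\bf 9} (1996), 473--527.

\bibitem{BSW} R. Bocklandt, T. Schedler and M. Wemyss, Superpotentials and higher order derivations, {\it J. Pure Appl. Algebra} {\bf 214} (2010), 1501--1522.

\bibitem{CSV} A. Chirvasitu, S.~P. Smith and M. Vancliff, A geometric invariant of 6-dimensional subspaces of $4\times4$ matrices, {\it Proc. Amer. Math. Soc.} {\bf 148} (2020), 915--928.

\bibitem{Ge} V. G\'elinas, Contributions to the stable derived categories of Gorenstein rings, arXiv:2610.32074.

\bibitem{LL} T. Lambre and P. Le Meur, Duality for differential operators of Lie-Rinehart algebras, {\it Pacific J. Math.} {\bf 297} (2018), 405--454; arXiv:1709.03973.

\bibitem{Ma} Yu.~V. Matiyasevich, {\it Hilbert's Tenth Problem}, MIT Press, 1993.

\bibitem{Mi} H. Minamoto, Ampleness of two-sided tilting complexes, {\it Int. Math. Res. Not.} (2012), 67--101.

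\bibitem{Pi} D. Piontkovski, Coherent algebras and noncommutative projective lines, {\it J. Algebra} {\bf 319} (2008), 3280--3290.

\bibitem{Po} A. Polishchuk, Noncommutative proj and coherent algebras, {\it Math. Res. Lett.} {\bf 12} (2005), 63--74.

\bibitem{PP} A. Polishchuk and L. Positselski, {\it Quadratic Algebras}, University Lecture Series {\bf 37}, Amer. Math. Soc., 2005.

\bibitem{RR1} M.~L. Reyes and D. Rogalski, Graded twisted Calabi-Yau algebras are generalized Artin-Schelter regular, {\it Nagoya Math. J.} {\bf 245} (2022), 100--153.

\bibitem{RR2} M.~L. Reyes and D. Rogalski, Growth of graded twisted Calabi-Yau algebras, {\it J. Algebra} {\bf 539} (2019), 201--259.

\bibitem{Ri} G.~S. Rinehart, Differential forms on general commutative algebras, {\it Trans. Amer. Math. Soc.} {\bf 108} (1963), 195--222.

\bibitem{Sc} R. Schulz, Boundedness and periodicity of modules over QF rings, {\it J. Algebra} {\bf 101} (1986), 450--469.

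\bibitem{Sm} S.~P. Smith, Some finite dimensional algebras related to elliptic curves, {\it CMS Conf. Proc.} {\bf 19} (1996), 315--348.

\bibitem{VdB1} M. Van den Bergh, Existence theorems for dualizing complexes over non-commutative graded and filtered rings, {\it J. Algebra} {\bf 195} (1997), 662--679.

\bibitem{VdB2} M. Van den Bergh, Noncommutative quadrics, {\it Int. Math. Res. Not.} (2011), 3983--4026.

\end{thebibliography}

\end{document}
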